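\documentclass{amsart}
\usepackage{amssymb,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\softO}{\widetilde{O}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\Norm}[1]{\left\|#1\right\|_1}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Testing irreducibility over $\Q$ in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\Z[X]$ have degree $n$ and coefficients of $h$ bits. We give a Monte
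Carlo algorithm which decides whether $f$ is irreducible over $\Q$, and counts
its irreducible factors, in $(nh)^{1+o(1)}$ bit operations. In any number of
variables, a bounded number of values of $f$ suffices to decide
irreducibility. The proofs use the recent zero-free half-plane for Dedekind
zeta functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\in\Z[X]$ have degree $n$ and coefficients of $h$ bits. Our aim is to
decide whether $f$ is irreducible in $\Q[X]$ in little more time than it takes
to read $f$. We shall do this, and also find the number of irreducible factors
of each multiplicity, with a probabilistic algorithm that uses
$$ nh\cdot\exp\Bigl(O\bigl(\sqrt{\log(nh)\log\log(nh)}\,\bigr)\Bigr)
   =(nh)^{1+o(1)} $$
bit operations on every input (Theorem~\ref{thm:main}). The exponent $1$ is
best possible. The irreducibility test works with the same bound over any fixed
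number field (Corollary~\ref{cor:nf}). It looks only at a bounded number of
values of $f$, and this remains true for polynomials in several variables,
whatever their degree (Theorem~\ref{thm:multi}).

The usual way to test irreducibility is to factor. Zassenhaus~\cite{Zas} lifts
a factorization modulo a prime and searches through products of the local
factors. Irreducible polynomials with many local factors are the worst case for
this search. Lenstra, Lenstra and Lov\'asz~\cite{LLL} reached polynomial time by
lattice reduction, and Sch\"onhage~\cite{Sch} brought the cost down to about
$n^6+n^4h^2$. The knapsack method of van Hoeij~\cite{Hoe} is much faster in
practice. Belabas, van Hoeij, Kl\"uners and Steel~\cite{BHKS}, whose paper is
our starting point, proved that it runs in polynomial time. Their analysis was
sharpened in \cite{HN,HHN}, but the bounds remain far above the size of the
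input. In several variables, the black box method of Kaltofen and
Trager~\cite{KT} interpolates $f$ on a plane from about $n^2$ values and
factors the result.

There are also tests which avoid lattices. Comparing the degrees of the factors
modulo a few primes works well when the Galois group is large, see \cite{Riv}.
Adleman and Odlyzko~\cite{AO} and Monagan~\cite{Mon} look for values of $f$
which are prime or nearly so, and no good bound is known for that search.
Weinberger~\cite{Wei} used Kronecker's theorem that the number $s$ of distinct
irreducible factors is the average number of roots of $f$ modulo a prime. Under
the generalized Riemann hypothesis this gives $s$ in polynomial time. However, if
$f$ defines a Galois extension, only one prime in $n$ yields a root. Each prime
costs at least $n$ operations, so even sampling the primes at random takes
quadratic time.

We exchange the roles of the prime and the root. We choose an integer $k$ at
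random and ask for the primes in $(x,x^2]$ which divide $f(k)$, where $x$ is a
fixed power of $n+h$. Suitably weighted, their number has mean about $s$ and
variance $O(s)$, \emph{for every Galois group}. This is a uniform version of a
computation of Tur\'an~\cite{Tur}. The range is far too long for trial division,
so we find the primes with Lenstra's elliptic curve method~\cite{Len}. Its
running time is conjectural for individual primes. As in
Pomerance~\cite{Pom}, we prove it outside an exceptional set, and we show that
this set is too thin to affect the count. Finally, counting $s$ exactly takes
about $s$ values. We can afford them because, by Dobrowolski's
theorem~\cite{Dob}, a polynomial with many non-cyclotomic factors has large
coefficients. The cyclotomic factors are recognized separately.

The algorithm does not produce the non-cyclotomic factors, so we do not obtain
factorization itself in almost linear time. It can err in either direction, with
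a probability that repetition makes as small as we like. Its analysis uses the
zero-free half-plane quoted as Theorem~\ref{thm:zero}, which is so far available
in preprints. That statement also follows from the generalized Riemann
hypothesis, and all other results we use are long established.

\section{Notations}\label{sec:not}

Let $f\in\Z[X_1,\dots,X_m]$ be non-zero. We are given integers $n,h\geq1$ such
that $f$ has total degree at most $n$ and $\Norm{f}\leq2^h$, where $\Norm{f}$ is
the sum of the absolute values of the coefficients. We write
$$ f=c\,g_1^{e_1}\cdots g_s^{e_s},\qquad g=g_1\cdots g_s,\qquad
   g_I=\prod_{i\in I}g_i\quad(I\subseteq\{1,\dots,s\}), $$
where $c\in\Z$ and the $g_i$ are non-constant, primitive, irreducible and
pairwise coprime. We call $f$ \emph{irreducible} if $s=1$ and $e_1=1$. Except in
Theorem~\ref{thm:multi} we assume that
\begin{equation}\label{eq:pos}
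 m=1,\quad\text{or}\quad m=2\text{ and $g(X,0)$ is squarefree of degree
 $\deg g$.}
\end{equation}
If $M$ is the Mahler measure, then
$\Norm{g_I}\leq4^nM(g_I)\leq4^nM(f)\leq4^n2^h$.

Put
$$ N:=n+h+16,\qquad x:=N^A,\qquad L(z):=\exp\sqrt{\log z\log\log z}, $$
where $A$ is a large constant integer. A quantity is \emph{negligible} if it is
$O(N^Cx^{-\gamma})$, where $C$, $\gamma>0$ and the implied constant do not depend
on $A$. We choose $A$ so large that $x$ exceeds the absolute constants that
occur, and that the negligible quantities that occur are as small as required.
Only the constants in running times and in sizes of numbers may depend on $A$.
In particular $L(x^2)=L(N)^{O(1)}$.

Let $\PP$ be the set of primes in $(x,x^2]$. A \emph{sample} is a uniformly
random point $k\in\{1,\dots,x^5\}^m$. For $q\leq x^4$, a sample lies in a given
residue class modulo $q$ with probability
\begin{equation}\label{eq:unif}
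 q^{-m}\bigl(1+O(1/x)\bigr).
\end{equation}
Let $\delta_I(q)$ be the proportion of points of $(\Z/q\Z)^m$ at which $g_I$
vanishes. Since $g_I$ is primitive, $\delta_I(p)\leq n/p$ for every prime $p$.

For a number field $F$ we denote by $\Delta_F$ the absolute value of its
discriminant and by $\rho_F(p)$ the number of its prime ideals of norm $p$.

\begin{theorem}[{Liu \cite[Theorem 17.1]{Liu}}]\label{thm:zero}
There is an absolute constant $\theta<1$ such that, for every number field $F$,
the Dedekind zeta function $\zeta_F$ has no zero with real part greater than
$\theta$.
\end{theorem}

This extends the quasi-Riemann hypothesis of \cite{OAI}. One may take
$\theta=31/32$, and an independent formalized proof for this value is reported in
\cite{Ban}. We fix this value and put $\beta:=(1-\theta)/2$.

Running times count bit operations, and $\softO$ hides powers of $\log N$ and of
the logarithm of its argument. We freely use the softly linear algorithms for
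multiplication, division, integer gcd and multipoint evaluation in \cite{GG}.
We bound expected running times. Stopping an algorithm at ten times such a bound
gives a worst case bound and adds at most $1/10$ to the error probability.

\section{General description}

The method has two parts. The first reads $s$ from the primes dividing a few
values of $f$, and the second finds those primes.

\subsection{Sample}

We need two lemmas. The first is proved in Section~\ref{sec:uni} for $m=1$ and
in Section~\ref{sec:multi} for $m=2$. The second is proved in
Section~\ref{sec:ana}.

\begin{lemma}\label{lem:local}
There are number fields $F_1,\dots,F_s$ of degree at most $n$ with
$\log\Delta_{F_i}\leq N^{O(1)}$, and a set of $N^{O(1)}$ \emph{bad} primes, such
that for every other prime $p$ and every $I$,
$$ \delta_I(p)=\frac1p\sum_{i\in I}\rho_{F_i}(p)+O(n^2p^{-3/2}),\qquad
   \delta_I(p^2)=O(n^2p^{-2}). $$
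\end{lemma}

\begin{lemma}\label{lem:mertens}
For every number field $F$ of degree $d$,
$$ \sum_{p\in\PP}\rho_F(p)\frac{\log p}{p}
   =\log x+O\bigl(x^{-\beta/3}(\log\Delta_F+d)\bigr). $$
\end{lemma}

For $p\in\PP$ let $\lambda_p:=\log p/\log x\in(1,2]$, and define
$$ Z_I(k):=\sum_{p\in\PP,\ p\mid g_I(k)}\lambda_p. $$

\begin{proposition}\label{prop:mom}
If $I\neq\emptyset$ and $k$ is a sample, then
$$ \bigl|\E Z_I(k)-\abs{I}\bigr|\leq1/20\qquad\text{and}\qquad
   \Var Z_I(k)\leq3\abs{I}. $$
\end{proposition}
\begin{proof}
Let $S:=\sum_{p\in\PP}\delta_I(p)\lambda_p$. We compare $S$ with
$\sum_{i\in I}\sum_{p\in\PP}\rho_{F_i}(p)\lambda_p/p$. A bad prime contributes
$O(n^2/x)$ to either sum, and the error terms of Lemma~\ref{lem:local} add up to
$O(n^2x^{-1/2})$. So $S-\abs{I}$ is negligible by Lemma~\ref{lem:mertens}. For
distinct primes we have $\delta_I(pq)=\delta_I(p)\delta_I(q)$. From
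\eqref{eq:unif} and $\lambda_p\leq2$ we get
$$ \E Z_I=S\bigl(1+O(1/x)\bigr),\qquad
   \E Z_I^2\leq(S^2+2S)\bigl(1+O(1/x)\bigr). $$
Since $\abs{I}\leq n$, the mean is $\abs{I}$ and the variance is at most
$2\abs{I}$, up to negligible terms.
\end{proof}

\subsection{Extract the small primes}

An integer is \emph{$y$-smooth} if it has no prime factor greater than $y$. Call
an integer $r\geq16$ \emph{exceptional} if the interval
$[r+1-\sqrt r,\,r+1+\sqrt r\,]$ contains fewer than $\sqrt r/L(r)^3$ integers
which are $L(r)$-smooth. The primes which divide values of $f$ may have density
as small as $1/n$, so we need a bound for the exceptional set that saves a power.
It is proved in Section~\ref{sec:ana}.

\begin{lemma}\label{lem:smooth}
For large $z$ there are at most $z^{1-\beta/3}$ exceptional integers in
$(z,2z]$.
\end{lemma}

To a triple $(a,\xi,\upsilon)$ in a ring we attach the curve $Y^2=X^3+aX+b$,
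where $b=\upsilon^2-\xi^3-a\xi$, and its point $P=(\xi,\upsilon)$. Lenstra
\cite[Proposition 1.16]{Len} proved the following. Let $p>3$ be prime and let $S$
be a set of integers in $[p+1-\sqrt p,\,p+1+\sqrt p\,]$. Then the proportion of
triples in $\F_p^3$ whose curve is non-singular and has its number of points in
$S$ is at least
\begin{equation}\label{eq:lenstra}
 c_0\,\frac{\abs{S}-2}{\sqrt p\,\log p},
\end{equation}
where $c_0>0$ is absolute.

We shall \emph{split} an integer $w\geq1$ \emph{along} an integer $t$. By this we
mean writing $w=w_1w_2$, where $w_1$ is the largest divisor of $w$ composed of
primes dividing $t$. This takes softly linear time, because
$w_1=\gcd(w,t^{2^j}\bmod w)$ as soon as $2^j\geq\log_2w$.

\begin{proposition}\label{prop:ecm}
Let $V$ be a non-zero integer of $v\leq x$ bits. In expected time
$v\,L(N)^{O(1)}$ one can compute a list of pairs $(p,e)$, where $p\in\PP$ and
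$e\geq1$ is the exponent of $p$ in $V$. With probability at least $1-1/x$ the
list includes every non-exceptional prime of $\PP$ which divides $V$.
\end{proposition}
\begin{proof}
Let $y:=\lceil L(x^2)\rceil$ and $D:=(y!)^{\lceil\log_2(2x^2)\rceil}$. Every
$y$-smooth integer up to $2x^2$ divides $D$. Let $\Psi\in\Z[a,\xi,\upsilon]$ be
the $D$-th division polynomial of the curve, evaluated at $P$. On a non-singular
curve over $\F_p$, $p\in\PP$, it vanishes if and only if $DP=0$. It can be
evaluated in any commutative ring with $O(\log D)=\softO(y)$ operations. Indeed,
the recurrences of \cite[Exercise 3.7]{Sil} express the polynomial of index $j$
through at most five with index near $j/2$, and they involve no division once the
factor $2Y$ is removed from the polynomials of even index.

We maintain a factorization of $\abs{V}$ into pairwise coprime parts, starting
with a single part. In one round, for each part $w$, we evaluate $\Psi$ at a
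uniformly random triple modulo $w$ and split $w$ along the result. Parts equal to
$1$ are dropped. A round costs $\softO(yv)$. After $O(y^3\log^2x)$ rounds we
write each part as $r^e$ with $e$ maximal, which takes softly linear time
\cite{BLP}. We output $(r,e)$ if $r$ lies in $(x,x^2]$ and is prime. The running
time is as claimed, and every pair in the list is correct.

For a prime $q$, let $\pi_q$ be the proportion of triples in $\F_q^3$ at which
$\Psi$ vanishes. Let $p\in\PP$ be non-exceptional. Applying \eqref{eq:lenstra} to
the $y$-smooth integers gives $\pi_p\gg1/(y^3\log x)$. Next take a prime
$\ell\in(y,2y]$, so that $\ell\nmid D$, and apply \eqref{eq:lenstra} to the
multiples of $\ell$. There are at least $\sqrt p/y-1$ of them. If $\ell$ divides
the number of points of a curve, then at least half of its affine points have
order divisible by $\ell$. Hence $1-\pi_p\gg1/(y\log x)$.

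Suppose that $p$ and another prime $q$ divide the same part. The reductions of
the triple modulo $p$ and $q$ are independent, so a round separates them with
probability
$$ \pi_p(1-\pi_q)+(1-\pi_p)\pi_q\geq\min(\pi_p,1-\pi_p)\gg1/(y^3\log x). $$
With a suitable constant in the number of rounds, they stay together to the end
with probability at most $x^{-3}$. There are at most $x^2$ such pairs, and a
prime of $\PP$ which has been separated from all other primes is output.
\end{proof}

\subsection{Conclude}

\begin{theorem}\label{thm:lists}
Let $k_0,k_1,\dots,k_R$ be independent samples, where $1\leq R=O(N^3)$. From the
values $f(k_j)$ one can compute lists $\LL_1,\dots,\LL_R$ in expected time
$RN\,L(N)^{O(1)}$ such that the following holds, except with negligible
probability. For each $j\geq1$, no prime of $\PP$ divides two of
$g_1(k_j),\dots,g_s(k_j)$, and
$$ \LL_j=\{(p,e_i)\ :\ p\in\PP,\ 1\leq i\leq s,\ p\mid g_i(k_j)\}. $$
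\end{theorem}
\begin{proof}
Each value has $O(N\log x)$ bits. It is zero with probability at most $n/x^5$,
and in that case we give up. Otherwise we split $\abs{f(k_j)}$ along $f(k_0)$,
and obtain $\LL_j$ by applying Proposition~\ref{prop:ecm} to the part coprime to
$f(k_0)$. This removes the primes dividing $c$, since $c\mid f(k_0)$.

Fix $k_0$ with $f(k_0)\neq0$. Let $T$ be the set of primes in $\PP$ which are
bad, exceptional, or divide $f(k_0)$. Then $\sum_{p\in T}1/p$ is negligible. For
the exceptional primes this follows from Lemma~\ref{lem:smooth} by summing over
dyadic intervals, and the others are at most $N^{O(1)}\log x$ in number. By
\eqref{eq:unif} and Lemma~\ref{lem:local}, the probability that some $g(k_j)$,
$j\geq1$, is divisible by a prime of $T$ or by the square of a prime of $\PP$ is
$$ O\Bigl(Rn\sum_{p\in T}p^{-1}+Rn^2\sum_{p\in\PP}p^{-2}\Bigr), $$
which is negligible. Outside this event, a prime $p\in\PP$ dividing $g(k_j)$
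divides exactly one $g_i(k_j)$, has exponent $e_i$ in $f(k_j)$, survives the
splitting, and is not exceptional. No other prime of $\PP$ survives. So all the
lists are right, except with a further probability of at most $R/x$.
\end{proof}

\begin{corollary}\label{cor:irr}
From the values of $f$ at $1001$ samples one can decide whether $f$ is
irreducible in expected time $N\,L(N)^{O(1)}$, with error probability at most
$1/20$.
\end{corollary}
\begin{proof}
Take $R=1000$ and compute
$\bar Z:=R^{-1}\sum_j\sum_{(p,e)\in\LL_j}\lambda_p$ to within $1/20$. Answer
``irreducible'' if the result lies in $(1/2,3/2)$ and all exponents in the lists
are $1$.

When the lists are right, $\bar Z$ is the average of $Z_I(k_1),\dots,Z_I(k_R)$
for $I=\{1,\dots,s\}$. If $s=0$ this is $0$. Otherwise we apply Chebyshev's
inequality and Proposition~\ref{prop:mom} to this average. If $s=1$, it differs
from its mean by less than $0.4$, except with probability $3/(0.16R)<0.02$. Then
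the computed value lies in $(1/2,3/2)$, some list is non-empty, and all exponents
equal $e_1$, so the answer is correct. If $s\geq2$, a computed value below $3/2$
requires a deviation of more than $s-1.6$. This has probability at most
$3s/(R(s-1.6)^2)<0.04$.
\end{proof}

\section{The case $\Q[X]$}\label{sec:uni}

Now $m=1$, and $f$ is given by its coefficients.

\begin{proof}[Proof of Lemma~\ref{lem:local} for $m=1$]
We may assume $s\geq1$. Let $g$ have degree $d$ and leading coefficient $\ell_g$.
The bad primes are the divisors of $\ell_g\disc g$, a non-zero integer with
$N^{O(1)}$ bits by Hadamard's bound. Let $F_i:=\Q(\alpha_i)$, where
$g_i(\alpha_i)=0$. Since $\ell_g\alpha_i$ is a root of the monic integer
polynomial $\ell_g^{d-1}g(X/\ell_g)$, the discriminant of that polynomial is a
multiple of $\Delta_{F_i}$. So $\log\Delta_{F_i}\leq N^{O(1)}$. If $p$ is not
bad, $g_i$ has $\rho_{F_i}(p)$ roots modulo $p$ by the Dedekind--Kummer theorem.
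The roots of $g$ modulo $p$ are simple, so each belongs to one $g_i$ and has one
lift modulo $p^2$. Thus $\delta_I(p)=\sum_{i\in I}\rho_{F_i}(p)/p$ and
$\delta_I(p^2)\leq n/p^2$.
\end{proof}

To find $s$ exactly we need more samples. The next two lemmas show that we can
afford $\min(n,h)$ of them, and that up to logarithmic factors this is enough.

\begin{lemma}\label{lem:eval}
The values of $f$ at $r\leq\min(n,h)$ samples can be computed in time
$\softO(nh)$.
\end{lemma}
\begin{proof}
Let $B:=x^5$ and $Q:=(X-k_1)\cdots(X-k_r)$. Newton's interpolation formula gives
$$ X^j\bmod Q=\sum_{i\leq\min(j,r-1)}\sigma_{j-i}(k_1,\dots,k_{i+1})\,
   (X-k_1)\cdots(X-k_i), $$
where $\sigma_{j-i}$ is the sum of the $\binom ji$ monomials of degree $j-i$.
Hence $\Norm{X^j\bmod Q}\leq(2B+1)^j$.

For $l=0,1,\dots$ cut $f$ into blocks of $r2^l$ consecutive coefficients, each
viewed as a polynomial of degree less than $r2^l$, until there is only one block.
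The remainder of a block modulo $Q$ has coefficients of fewer than
$W_l=O(h+r2^l\log B)$ bits. We obtain it from the remainders of its two halves
and from $X^{r2^{l-1}}\bmod Q$, and we obtain the latter by repeated squaring.
Since $Q$ is monic we may compute modulo $2^{W_l+1}$, so a block costs
$\softO(rW_l)$. There are $O(n/(r2^l))$ blocks, so each of the $O(\log N)$ levels
costs $\softO(nh+nr)$. Finally we evaluate $f\bmod Q$ at the $k_j$, modulo a
power of $2$ with $\softO(n+h)$ bits, in time $\softO(r(n+h))$. All these bounds
are $\softO(nh)$.
\end{proof}

Call $g_i$ \emph{cyclotomic} if $g_i=\pm\Phi_t$ for a cyclotomic polynomial
$\Phi_t$. Since $\deg\Phi_t\geq\sqrt{t/2}$, we then have $t\leq2n^2$.

\begin{lemma}\label{lem:dob}
There is an absolute integer constant $C$ such that at most
$\bar s:=\min(n,Ch\lceil\log N\rceil^3)$ of the $g_i$ are not cyclotomic.
\end{lemma}
\begin{proof}
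This is a well known consequence of Dobrowolski's theorem~\cite{Dob}, which gives
$\log M(g_i)\gg(\log N)^{-3}$ when $\pm g_i$ is monic, not cyclotomic and not
$X$. If $\pm g_i$ is not monic, then $M(g_i)\geq2$. Now use
$\prod_iM(g_i)\leq M(f)\leq2^h$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $f\in\Z[X]$ be non-zero, of degree at most $n$, with $\Norm{f}\leq2^h$. There
is a probabilistic algorithm which uses $nh\,L(N)^{O(1)}=(nh)^{1+o(1)}$ bit
operations and, with probability at least $3/4$, outputs
\begin{enumerate}
\item all $t$ with $\Phi_t\mid f$, together with the multiplicity of $\Phi_t$ in
$f$, and
\item for each $e$, the number of non-cyclotomic irreducible factors of $f$ of
multiplicity $e$.
\end{enumerate}
In particular it finds the number of irreducible factors of $f$ in $\Q[X]$ and
decides whether $f$ is irreducible.
\end{theorem}
\begin{proof}
Let $J$ be an odd integer of size a large constant times $\log N$. Besides $k_0$,
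take $J$ batches of $100\bar s$ samples each, so that
$R=100\bar sJ=\softO(\min(n,h))$. By Lemma~\ref{lem:eval} the values cost
$\softO(nh)$. We compute the lists of Theorem~\ref{thm:lists}. This is within the
time bound because $RN=\softO(nh)$.

For each pair $(p,e)\in\LL_j$ we compute a label $t$. It is the multiplicative
order of $k_j$ modulo $p$ if this order exists and is at most $2n^2$, and $t=0$
otherwise. For this we factor $p-1$ by Dixon's algorithm~\cite{Dix}, in expected
time $L(p)^{O(1)}$. There are $\softO(RN)$ pairs, so this is also within the
bound.

If $p\mid\Phi_t(k_j)$ with $t\leq2n^2$, then $k_j$ has order $t$ modulo $p$,
because $p>t$. Suppose on the other hand that $p\mid g_i(k_j)$, that $g_i$ is not
cyclotomic, and that the label is some $t>0$. Then $p$ divides
$\Res(g_i,X^t-1)$, a non-zero integer of absolute value at most $\Norm{g_i}^t$.
As $i$ and $t$ vary, this confines $p$ to a set of $N^{O(1)}$ primes that depends
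only on $f$. Each of those in $\PP$ divides $g(k_j)$ with probability $O(n/x)$.
Therefore, except with negligible probability, the lists are right and the label
of every pair tells whether it comes from a cyclotomic factor, and from which
one.

For (1), we output every $(t,e)$ with $t>0$ that occurs. By the Cauchy--Schwarz
inequality and Proposition~\ref{prop:mom}, for each $i$,
$$ \Pr\bigl(Z_{\{i\}}>0\bigr)\geq\frac{(\E Z_{\{i\}})^2}{\E Z_{\{i\}}^2}
   \geq\frac{0.95^2}{3+1.05^2}>\frac15. $$
So the probability that some cyclotomic factor is missed is at most
$n(4/5)^R\leq1/100$.

For (2), let $I_e$ be the set of $i$ such that $e_i=e$ and $g_i$ is not
cyclotomic. The sum of $\lambda_p$ over the pairs $(p,e)\in\LL_j$ with label $0$
is $Z_{I_e}(k_j)$. We compute the average of these sums over each batch to within
$1/20$, for which $O(\log N)$ bits of each $\lambda_p$ suffice, and round it to
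the nearest integer. The result is $\abs{I_e}$ unless the average differs from
its mean by at least $0.4$. By Proposition~\ref{prop:mom} and
Lemma~\ref{lem:dob}, this has probability at most
$3\abs{I_e}/(100\bar s\cdot0.16)<1/5$. We output the median over the $J$ batches.
By Chernoff's bound, it is right for all $e\leq n$ except with probability
$1/100$.

The error probability, including the $1/10$ for stopping a long run, is less than
$1/4$.
\end{proof}

\begin{corollary}\label{cor:nf}
Fix a number field $K=\Q(\alpha)$ of degree $d$, with $\alpha$ integral. Let
$f\in\Z[\alpha][X]$ have degree $n\geq1$, and suppose that the coordinates of its
coefficients in the basis $1,\alpha,\dots,\alpha^{d-1}$ have at most $h$ bits.
Then irreducibility of $f$ in $K[X]$ can be decided in $nh\,L(N)^{O(1)}$ bit
operations, with error probability at most $1/4$. The constants depend on
$\alpha$.
\end{corollary}
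\begin{proof}
Following Trager~\cite{Tra}, let $f_u\in\Z[X]$ be the norm of $f(X-u\alpha)$,
where $u$ is random in $\{1,\dots,100(nd)^2\}$. If $f$ is reducible, so is $f_u$.
If $f$ is irreducible, the roots of $f_u$ are all conjugate, and they are
distinct for all but $(nd)^2$ values of $u$. We have
$\log\Norm{f_u}=\softO(N)$. The value of $f_u$ at a sample $k$ is the norm of
$f(k-u\alpha)$, which binary splitting computes in time $\softO(nh)$. Now apply
Corollary~\ref{cor:irr} to $f_u$.
\end{proof}

\section{The case $\Q[X_1,\dots,X_m]$}\label{sec:multi}

We first treat two variables, and then restrict a general $f$ to a random plane.
We use two results of Gao~\cite[Theorems 2.3 and 5.1]{Gao}.
\begin{itemize}
\item[(a)] Let $G$ be a polynomial of bidegree $(d_1,d_2)$ in $X,Y$ with
$\gcd(G,\partial_XG)=1$, over a field of characteristic $0$ or greater than
$(2d_1-1)d_2$. Consider the polynomials $U$ of bidegree at most $(d_1-1,d_2)$
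such that $\partial_Y(U/G)=\partial_X(V/G)$ for some $V$ of bidegree at most
$(d_1,d_2-1)$. The dimension of this space is the number of absolutely
irreducible factors of $G$.
\item[(b)] Let $G\in\Q[X_1,\dots,X_m]$ have degree $d$, and draw the coordinates
of $\mathbf a,\mathbf b,\mathbf c$ independently and uniformly from a finite set
$S\subset\Q$. With probability at least $1-2d^3/\abs{S}$, all absolutely
irreducible factors of $G$ remain absolutely irreducible after the substitution
$\mathbf aX+\mathbf bY+\mathbf c$.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:local} for $m=2$]
We may assume $s\geq1$. Let $g^0:=g(X,0)$, with leading coefficient $\ell_g$ and
splitting field $\Omega$. By \eqref{eq:pos} we can write $g=\ell_gG_1\cdots G_r$,
where the $G_j$ are absolutely irreducible and monic in $X$. The absolute Galois
group of $\Q$ permutes the $G_j$, with one orbit for each $g_i$. Let $F_i$ be the
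field generated by the coefficients of one $G_j$ in the $i$-th orbit, and let
$\alpha$ be a root of $G_j(X,0)$. Since $g^0$ is squarefree, an automorphism
which fixes $\alpha$ fixes $G_j$. So $F_i\subseteq\Q(\alpha)\subseteq\Omega$, and
the bounds for $F_i$ follow as in the case $m=1$.

For $G=g$, the dimension in (a) is the nullity of a linear system in $(U,V)$
minus the nullity of the system obtained by setting $U=0$. Both have integer
matrices with $O(n^2)$ rows and columns and entries of $O(N)$ bits. In each
matrix choose a non-zero minor of largest size, and choose a non-zero coefficient
of $g$ of highest degree in $Y$. The bad primes are those up to $2n^2$ and those
dividing one of these three integers or $\ell_g\disc g^0$. There are $N^{O(1)}$
of them.

Let $p$ be any other prime, and let a bar denote reduction modulo a prime of
$\Omega$ above $p$. The $G_j$ are integral at this prime by Gauss's lemma. We
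have $\gcd(\bar g,\partial_X\bar g)=1$, because $\bar g^0$ is squarefree and the
leading coefficient of $\bar g$ in $X$ is a non-zero constant. By (a), $\bar g$
has exactly $r$ absolutely irreducible factors. So the $\bar G_j$ are absolutely
irreducible and distinct. The prime $p$ is unramified in $\Omega$, and $\bar G_j$
is defined over $\F_p$ if and only if the Frobenius automorphism fixes $G_j$. In
the $i$-th orbit this happens $\rho_{F_i}(p)$ times.

An absolutely irreducible plane curve of degree $d$ over $\F_p$ has
$p+O(d^2\sqrt p)$ affine points, by Weil's bound in the form of \cite{AP}. A
point of $\F_p^2$ on a $\bar G_j$ not defined over $\F_p$ also lies on a
conjugate of $\bar G_j$, and by B\'ezout's theorem at most $n^2$ points lie on
two of the curves. This gives the formula for $\delta_I(p)$.

Finally, $\bar g$ has at most $np$ zeros in $\F_p^2$, and at most $n^2$ of them
are zeros of $\partial_X\bar g$. Those have at most $p^2$ lifts to zeros modulo
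$p^2$, and the others have $p$ lifts. Hence
$\delta_I(p^2)\leq(n^2p^2+np^2)/p^4$.
\end{proof}

\begin{theorem}\label{thm:multi}
Let $f\in\Z[X_1,\dots,X_m]$ be non-zero, of total degree at most $n$, with
$\Norm{f}\leq2^h$. Irreducibility of $f$ over $\Q$ can be decided, with error
probability at most $1/4$, from the values of $f$ at $1001$ random integer points
whose coordinates have $O(\log N)$ bits. Apart from these evaluations, the
algorithm uses $(N+m)\,L(N)^{O(1)}$ bit operations.
\end{theorem}
\begin{proof}
Take $S=\{1,\dots,400n^3\}$ in (b) and let
$f_*:=f(\mathbf aX+\mathbf bY+\mathbf c)$. If $f$ is constant then $f_*=f$.
Otherwise let $d=\deg g$. Since $g$ is squarefree, a general line meets $g=0$ in
$d$ distinct points. So the resultant of $g(\mathbf aX+\mathbf c)$ and its
derivative, taken with formal degrees $d$ and $d-1$, is a non-zero polynomial of
degree at most $2n^2$ in $(\mathbf a,\mathbf c)$. With probability at least
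$1-(2n^2+2n^3)/\abs{S}\geq99/100$, this resultant does not vanish and the
conclusion of (b) holds for $g$.

In that case $g(\mathbf aX+\mathbf c)$ is squarefree of degree $d$. The
absolutely irreducible factors of $g$ restrict to pairwise coprime absolutely
irreducible polynomials, and the Galois group permutes these in the same way. So
$f_*$ has the same $s$ and $e_1,\dots,e_s$ as $f$, and it satisfies
\eqref{eq:pos}. Moreover $\Norm{f_*}\leq2^h(3\abs{S})^n$, so passing to $f_*$
replaces $N$ by $O(N\log N)$. Apply Corollary~\ref{cor:irr} to $f_*$, whose
values are values of $f$.
\end{proof}

\begin{remark}
If $f$ is given as a list of $t$ terms, the test costs $t(n+h+m)^{1+o(1)}$ bit
operations up to powers of $\log t$. A bound polynomial in $\log n$ is not to be
expected, because the problem is coNP-hard when the exponents are written in
binary \cite{CGHN}.
\end{remark}

\section{The analytic estimates}\label{sec:ana}

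It remains to prove Lemmas~\ref{lem:mertens} and~\ref{lem:smooth}. Both follow
from one standard estimate, which is the only place where
Theorem~\ref{thm:zero} is used. Let
$$ \varphi(u):=\max(0,1-\abs{u}),\qquad
   \varphi_\eta(u):=\eta^{-1}\varphi(u/\eta). $$
The Fourier transform $\hat\varphi(t)=\int\varphi(u)e^{-itu}\,du$ satisfies
$0\leq\hat\varphi(t)\leq\min(1,4/t^2)$. Write
$-\zeta_F'/\zeta_F(w)=\sum_r\Lambda_F(r)r^{-w}$.

\begin{lemma}\label{lem:explicit}
Let $F$ have degree $d$. For real $t$, $a\geq0$ and $0<\eta\leq1$,
$$ \sum_r\frac{\Lambda_F(r)}{r^{1+it}}\,\varphi_\eta(\log r-a)
 =e^{-iat}\hat\varphi(\eta t)
 +O\Bigl(\frac{e^{-\beta a}}{\eta}
   \bigl(\log\Delta_F+d\log(\abs{t}+2/\eta)\bigr)\Bigr). $$
\end{lemma}
\begin{proof}
Let $w=\sigma+i\tau$ with $1-\beta\leq\sigma\leq2$, and put
$\mathcal E:=\log\Delta_F+d\log(\abs{\tau}+2)$. By
\cite[Lemmas 5.4 and 5.6]{LO}, there are $O(\mathcal E)$ non-trivial zeros
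$\varrho$ of $\zeta_F$ with $\abs{\operatorname{Im}\varrho-\tau}\leq1$, and
summing over them,
$$ \frac{\zeta_F'}{\zeta_F}(w)+\frac1{w-1}
   =\sum_\varrho\frac1{w-\varrho}+O(\mathcal E). $$
By Theorem~\ref{thm:zero} we have $\abs{w-\varrho}\geq\beta$, so the right hand
side is $O(\mathcal E)$.

The function $\tilde\varphi(z):=\int\varphi(u)e^{zu}du=(e^z+e^{-z}-2)/z^2$ is
entire, and it is $O(1/(1+\abs{z}^2))$ for $\abs{\operatorname{Re}z}\leq1$. By
Laplace inversion, our sum equals
$$ \frac1{2\pi i}\int_{\operatorname{Re}z=1}
   -\frac{\zeta_F'}{\zeta_F}(1+it+z)\,\tilde\varphi(\eta z)\,e^{az}\,dz. $$
Move the line to $\operatorname{Re}z=-\beta$. The only pole is at $z=-it$, and
its residue is the main term. The remaining integral is
$$ \ll e^{-\beta a}\int_{-\infty}^{\infty}
   \frac{\log\Delta_F+d\log(\abs{t}+\abs{\tau}+2)}{1+\eta^2\tau^2}\,d\tau, $$
which gives the error term.
\end{proof}

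\begin{proof}[Proof of Lemma~\ref{lem:mertens}]
Take $t=0$ and $\eta=x^{-\beta/2}$. Integrating over
$a\in[\log x+\eta,\,2\log x-\eta]$ gives a lower bound for
$\sum_{x<r\leq x^2}\Lambda_F(r)/r$, and integrating over
$a\in[\log x-\eta,\,2\log x+\eta]$ gives an upper bound. Both are
$\log x+O(x^{-\beta/2}(\log\Delta_F+d\log x))$. We have
$\Lambda_F(p)=\rho_F(p)\log p$ and $0\leq\Lambda_F(p^j)\leq d\log p$, so the
proper prime powers contribute $O(dx^{-1/3})$.
\end{proof}

For Lemma~\ref{lem:smooth} we count products of many small prime powers by a mean
square argument. Dirichlet polynomials are used for smooth numbers in short
intervals in a similar way in \cite{Sou,MR}.

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Put
$$ \kappa:=2\Bigl\lceil\sqrt{\log z/\log\log z}\,\Bigr\rceil,\qquad
   a:=\frac{\log z}{\kappa},\qquad \eta:=\frac1{4\sqrt z},\qquad
   T:=e^{\beta a/2}. $$
Then $e^a=L(z)^{1/2+o(1)}$, so $T$ grows faster than any power of $\log z$. Let
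$\mu$ be the measure which has mass $\Lambda_\Q(r)r^{-1}\varphi(\log r-a)$ at
$\log r$ for each positive integer $r$. Let $\nu$ be the probability density
$\varphi(u-a)$. Lemma~\ref{lem:explicit}, for $F=\Q$ and width $1$, gives
\begin{equation}\label{eq:close}
 \hat\mu(t)-\hat\nu(t)\ll T^{-2}\log z\qquad(\abs{t}\leq z).
\end{equation}
In particular $\mu^{*j}$ has total mass at most $2$ for $j\leq\kappa$. It is
supported on the logarithms of $L(z)$-smooth integers $r$ with
$\abs{\log r-ja}\leq j$. Its mass at $\log r$ is at most $(\log r)^j/r$, because
$\sum_{q\mid r}\Lambda_\Q(q)=\log r$.

We show that $H:=\mu^{*\kappa}*\varphi_\eta$ is rarely small on
$[\log z,\log z+1]$. By Fourier inversion write $H=H_0+H_1$, where $H_0$ comes
from the frequencies $\abs{t}\leq T$.

First consider $H_0$. From \eqref{eq:close} and $\abs{\hat\nu(t)}\leq4/t^2$ we
get, uniformly,
$$ H_0-\nu^{*\kappa}*\varphi_\eta\ll\kappa T^{-1}\log z=o(1/\kappa). $$
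The density $\varphi^{*\kappa}$ is even, log-concave and supported in
$[-\kappa,\kappa]$. By the central limit theorem its mass on $[2,\kappa]$ tends
to $1/2$. So for large $z$ it is at least $1/(4\kappa)$ on $[-2,2]$. Since
$\nu^{*\kappa}(u)=\varphi^{*\kappa}(u-\log z)$, it follows that
$H_0\geq1/(5\kappa)$ on $[\log z,\log z+1]$.

Next consider $H_1$. For $T<\abs{t}\leq z$, \eqref{eq:close} gives
$\abs{\hat\mu(t)}\leq1/T$, and so $\abs{\hat\mu(t)}^\kappa\leq z^{-\beta/2}$.
Using Plancherel's theorem twice,
$$ \int H_1^2=\frac1{2\pi}\int_{\abs{t}>T}
   \abs{\hat\mu(t)}^{2\kappa}\hat\varphi(\eta t)^2\,dt
   \leq z^{-\beta/2}\int\bigl(\mu^{*\kappa/2}*\varphi_\eta\bigr)^2
   +O(\eta^{-4}z^{-3}), $$
where the last term accounts for $\abs{t}>z$ and is $O(1/z)$. The integers $r$
which occur in $\mu^{*\kappa/2}$ satisfy $e^{-\kappa/2}\sqrt z\leq r\leq z$. For
any $u$, the sum of $1/r$ over those with $\abs{\log r-u}<\eta$ is at most
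$2\eta+e^{\kappa/2}z^{-1/2}\ll\eta e^{\kappa/2}$. Therefore
$$ \mu^{*\kappa/2}*\varphi_\eta\ll(e\log z)^{\kappa/2}=z^{o(1)} $$
everywhere. This function has integral at most $2$, so
$\int H_1^2\leq z^{-\beta/2+o(1)}$.

Let $U$ be the set of $u\in[\log z,\log z+1]$ with $H(u)<1/(8\kappa)$. On $U$ we
have $\abs{H_1}\gg1/\kappa$, so $U$ has measure at most $z^{-\beta/2+o(1)}$. Let
$r\in(z,2z]$ be an integer, and suppose that some $u\in[\log r,\log(r+1)]$ is not
in $U$. The integers $w$ with $\abs{\log w-u}<\eta$ satisfy
$$ \abs{w-(r+1)}\leq1+(2z+1)(e^\eta-1)\leq\sqrt r. $$
Only $L(z)$-smooth $w$ contribute to $H(u)$, and each contributes at most
$2\eta^{-1}(\log3z)^\kappa/z$. So the number of these is at least
$$ \frac{\sqrt z}{64\kappa(\log3z)^\kappa}=\frac{\sqrt z}{L(z)^{2+o(1)}}
   \geq\frac{\sqrt r}{L(r)^3}, $$
and $r$ is not exceptional. Hence for each exceptional $r\in(z,2z]$ the set $U$
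contains the interval $[\log r,\log(r+1)]$, which has length at least $1/(3z)$.
There are thus at most $z^{1-\beta/2+o(1)}$ such $r$.
\end{proof}

\end{document}
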